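\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathcal J}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pf}{PF}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}

\title[The spectral radius for every variance profile]{The spectral radius of inhomogeneous random matrices: two-sided bounds for every variance profile}
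\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be a real Gaussian matrix with independent centered entries and an arbitrary variance profile $S$. We determine its spectral radius $\rho(A)$ up to universal constants. We prove (1) that the tails of $\rho(A)^2$ are comparable, from above and below, to those of the Perron root of $\diag(g_i^2)S$, where the $g_i$ are independent standard Gaussians; (2) a deterministic, dimension-free formula for $\E\rho(A)$, which is the counterpart for the spectral radius of the theorem of Lata{\l}a, van Handel and Youssef on the operator norm; (3) a two-sided tail comparison for all independent symmetric unimodal entries, with no moment assumption; and (4) an upper bound for matrices with independent rows, which for complex Gaussian entries loses only a factor $1+\epsilon$ in the radius. The lower bounds come from an exact formula for the law of the sign of $\det(r-A)$. The upper bounds come from a replacement principle for resultants.
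\end{abstract}

\maketitle

\section{Introduction}

Consider an $n\times n$ matrix $A=(a_{ij})$ whose entries are independent and centered, and let $S=(\E|a_{ij}|^2)$ be its variance profile. This paper determines the order of magnitude of the spectral radius $\rho(A)$ when nothing is assumed about $S$.

The question goes back to May's work on the stability of large ecosystems \cite{May}. The recursion $u_{t+1}=Au_t$ is asymptotically stable exactly when $\rho(A)<1$, and the stability of $\dot u=-ru+Au$ is decided by the rightmost eigenvalue of $A$. In such models $S$ describes an interaction network, which may be sparse, directed and very irregular.

For i.i.d.\ entries of variance $1/n$ one has $\rho(A)\to1$; see \cite{Geman,BaiYin} and, under the second moment alone, \cite{BCG}. If all variances are of order $1/n$, then $\rho(A)$ is close to $\sqrt{\rho(S)}$ \cite{AEK}. Upper bounds for classes of sparse profiles were obtained in \cite{BBK,HL}. Our starting point is the paper of Han \cite{Han}, who asked for the correct bound on $\rho(A)$ without any flatness assumption. Let $\sigma^2$ be the largest row or column sum of $S$ and $\sigma_*^2$ its largest entry. Han proved that $\rho(A)\le(1+\epsilon)\sigma$ when $\sigma_*\sqrt{\log n}\ll\sigma$, and refined $\sigma$ using the row sums of powers of $S$. He pointed out that these bounds lose precision on irregular profiles, and he left lower bounds open. Since then Han and Song \cite{HanSong} have proved the circular law for doubly stochastic profiles with $\sigma_*\to0$ and sufficiently regular entry laws, which gives a lower bound in that case. Han \cite{HanLDP} has also found the large deviation rate of $\rho(A)$ for classes of i.i.d.\ matrices. To our knowledge, no two-sided estimate valid for all profiles has been available, even for Gaussian entries.

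For the operator norm the corresponding problem is solved. After the bound $\E\|A\|\lesssim\sigma+\sigma_*\sqrt{\log n}$ of Bandeira and van Handel \cite{BvH}, Lata{\l}a, van Handel and Youssef \cite{LvHY} showed that for Gaussian entries $\E\|A\|$ is always comparable to the expected length of the longest row or column. They also gave a dimension-free formula for this quantity. Arguments about norms use convexity throughout. The spectral radius is not convex, subadditive or Lipschitz, and the answer turns out to have a different form. Example \ref{ex:stars} shows that none of $\sigma$, $\sqrt{\rho(S)}+\sigma_*\sqrt{\log n}$ and $\rho((a_{ij}^2))^{1/2}$ has the right order in general.

Our results express one principle: \emph{as far as the spectral radius is concerned, the randomness in a row can be replaced by a single scalar random variable, and what remains is a Perron--Frobenius problem.} They fall into three groups.
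\begin{enumerate}
\item Theorem \ref{thm:gauss} gives the tails and the expectation of $\rho(A)$ for real Gaussian entries and every $S$. Corollary \ref{cor:sym} puts the answer in closed form when $S$ is symmetric.
\item Theorem \ref{thm:unimodal} gives the tails for all symmetric unimodal entries. These may be heavy tailed or have an atom at zero, and their laws may all differ.
\item Theorems \ref{thm:rows} and \ref{thm:complex} give upper bounds for general independent rows and, with the sharp constant in the radius, for complex Gaussian entries.
\end{enumerate}

\textbf{Notation.} The letters $c,C$ denote positive universal constants, and $\asymp$ means equality up to such constants. Operations and inequalities on vectors are coordinatewise. For a vector $d$ we abbreviate $\diag(d)S$ to $dS$. The $i$-th row of $A$ is $a_i$, and $a_i\cdot v=\sum_ja_{ij}v_j$. We write $\|X\|_p=(\E|X|^p)^{1/p}$ and $s\vee t=\max(s,t)$, $s\wedge t=\min(s,t)$. The vectors $g=(g_i)$, $E=(E_i)$ and $U=(U_i)$ have i.i.d.\ coordinates which are, respectively, standard real Gaussian, exponential of mean one, and uniform on $(0,1)$. For a monotone, positively homogeneous map $F=(F_i):(0,\infty)^n\to[0,\infty)^n$, its \emph{Perron value} is
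$$
\pf(F)=\inf_{x\in(0,\infty)^n}\max_i\frac{F_i(x)}{x_i}.
$$
If $F(x)=Tx$ for a nonnegative matrix $T$, then $\pf(F)=\rho(T)$ by the Collatz--Wielandt formula.

\subsection{Gaussian matrices with an arbitrary profile}

\begin{definition}\label{def:theta}
For a nonnegative $n\times n$ matrix $S$, set
$$
\Theta(S)=\max_{k\ge0}\ \min_{I\subset[n],\,|I|\le k}\ \max\Big\{\rho\big((1+d)S\big):\ d\ge0,\ d|_I=0,\ \sum_id_i\le\log(k+2)\Big\}.
$$
\end{definition}

Thus one may amplify the rows of $S$ with a total budget $\log(k+2)$, after an opponent has protected $k$ of them. Only integers $k\le n$ matter. A similar deletion of $k$ indices appears in the work of Lata{\l}a and \'Swi\k{a}tkowski \cite{LS} on norms of sign matrices.

\begin{theorem}\label{thm:gauss}(Gaussian spectral radius)
Let $A=(b_{ij}g_{ij})$, where $b_{ij}\ge0$ are arbitrary and the $g_{ij}$ are independent standard real Gaussians. Put $S=(b_{ij}^2)$. Then for every $r>0$,
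\begin{equation}\label{eq:gausstail}
\tfrac12\,\PP\big(\rho(g^2S)>r^2\big)\ \le\ \PP\big(\rho(A)>r\big)\ \le\ C\,\PP\big(\rho(g^2S)>r^2/C\big).
\end{equation}
Moreover,
\begin{equation}\label{eq:gaussmean}
\E\rho(A)\ \asymp\ \E\sqrt{\rho(g^2S)}\ \asymp\ \sqrt{\Theta(S)}.
\end{equation}
\end{theorem}

The constants depend neither on $n$ nor on $S$. Like $\rho(A)$, and unlike $\sigma$ and $\sigma_*$, the quantity $\Theta(S)$ is invariant under diagonal similarity. It vanishes exactly when $S$ is nilpotent.

Band matrices and matrices supported on undirected graphs have symmetric profiles. In this case $\Theta(S)$ can be evaluated. The entries $a_{ij}$ and $a_{ji}$ are still independent.

\begin{corollary}\label{cor:sym}(Symmetric profiles)
Suppose in addition that $b_{ij}=b_{ji}$. Let $\kappa_i=(\sum_jb_{ij}^4)^{1/4}$ and $\beta_i=\max_jb_{ij}$, with decreasing rearrangements $(\kappa_k^*)$ and $(\beta_k^*)$. Then
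$$
\E\rho(A)\ \asymp\ \sqrt{\rho(S)}+\max_k\kappa_k^*\big(\log(k+1)\big)^{1/4}+\max_k\beta_k^*\big(\log(k+1)\big)^{1/2}.
$$
\end{corollary}

The middle term has no counterpart in the formula of \cite{LvHY} for the norm. It cannot be omitted, by Example \ref{ex:stars}.

\subsection{Unimodal entries without moment assumptions}

A real random variable is \emph{symmetric unimodal} if its law is a mixture of a point mass at $0$ and an even density that is nonincreasing on $(0,\infty)$. Centered Gaussian, uniform, Laplace, Student and symmetric stable variables are examples. So are their products with independent Bernoulli variables.

\begin{definition}\label{def:lambda}
Let $A$ have independent symmetric unimodal entries. For $x\in(0,\infty)^n$ and $u\in(0,1)$ let
$$
Q_i(x,u)=\inf\{s\ge0:\PP(|a_i\cdot x|\le s)\ge u\}.
$$
For $u\in(0,1)^n$ let $\Lambda(u)$ be the Perron value of $x\mapsto(Q_i(x,u_i))_i$, and put $\Lambda=\Lambda(U)$.
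\end{definition}

\begin{theorem}\label{thm:unimodal}(Two-sided comparison)
Let $A$ have independent symmetric unimodal entries. For every $r>0$,
\begin{equation}\label{eq:sign}
\PP\big(\det(r-A)<0\big)=\tfrac12\,\PP(\Lambda>r),
\end{equation}
and
\begin{equation}\label{eq:twosided}
\tfrac12\,\PP(\Lambda>r)\ \le\ \PP\big(\rho(A)>r\big)\ \le\ C\,\PP(\Lambda>r/C).
\end{equation}
\end{theorem}

If $\det(r-A)<0$, then $A$ has a real eigenvalue larger than $r$. So \eqref{eq:twosided} also holds with $\rho(A)$ replaced by the largest real part of an eigenvalue, and $\Lambda$ gives the stability threshold of May's system up to a constant.

\begin{example}\label{ex:stable}
For Gaussian entries, $|a_i\cdot x|$ has the law of $|g_i|(Sx^2)_i^{1/2}$. Substituting $y=x^2$ in the Perron value shows that $\Lambda^2$ has the law of $\rho(g^2S)$. Thus \eqref{eq:gausstail} is a special case of \eqref{eq:twosided}. Likewise, if $a_{ij}=b_{ij}\xi_{ij}$ with i.i.d.\ symmetric $\alpha$-stable $\xi_{ij}$, then $\Lambda^\alpha$ has the law of the Perron root of $(|\xi_i|^\alpha b_{ij}^\alpha)_{ij}$, with one stable variable $\xi_i$ for each row.
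\end{example}

\subsection{Upper bounds for general rows and for complex entries}

The upper bound needs no symmetry or centering, and no independence inside a row. Suppose that the entries are complex and subexponential, meaning that $\sup_{p\ge1}\|a_{ij}\|_p/p<\infty$. For $x\ge0$ and $t>0$ put
\begin{equation}\label{eq:defN}
N_i(x,t)=\sup_{p\ge1}\ \Big(1\wedge\frac tp\Big)\sup_{v\in\C^n,\,|v|\le x}\|a_i\cdot v\|_p .
\end{equation}

\begin{theorem}\label{thm:rows}(Independent rows)
Let $A$ have independent rows and subexponential entries. Let $\Gamma$ be the Perron value of $x\mapsto(N_i(x,E_i))_i$. Then for every $r>0$,
$$
\PP\big(\rho(A)>Cr\big)\le C\,\PP(\Gamma>r).
$$
In particular, suppose that the entries are independent and centered, with $\|a_{ij}\|_p\le Kb_{ij}\sqrt p$ for all $p\ge1$. Then, with $S=(b_{ij}^2)$,
\begin{equation}\label{eq:subgauss}
\PP\big(\rho(A)>CKr\big)\le C\,\PP\big(\rho(ES)>r^2\big),\qquad \E\rho(A)\le CK\sqrt{\Theta(S)}.
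\end{equation}
\end{theorem}

\begin{theorem}\label{thm:complex}(Complex Gaussian entries)
Let $A$ have independent centered circular complex Gaussian entries with an arbitrary profile $S$. Let $\lambda_1,\dots,\lambda_n$ be its eigenvalues. For $r>0$ and $0<\epsilon\le1$,
$$
\E\,\#\{j:|\lambda_j|>e^\epsilon r\}\le\frac C{\epsilon^2}\log\frac1{\PP(\rho(ES)\le r^2)},\qquad
\PP\big(\rho(A)>e^\epsilon r\big)\le\frac C{\epsilon^2}\,\PP\big(\rho(ES)>r^2\big).
$$
\end{theorem}

The radius in Theorem \ref{thm:complex} is sharp: if each row of $S$ has one nonzero entry, then $\rho(A)^2$ and $\rho(ES)$ have the same law.

We note what is not proved here. Our lower bounds are for real entries only. For real entries we do not obtain sharp constants, so the $(1+\epsilon)$ bounds of \cite{Han} are not contained in our results. Finally, a lower bound by $\sqrt{\Theta(S)}$ does not hold for all subgaussian laws. It fails for random signs (Example \ref{ex:signs}).

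\subsection{Methods and further discussions}

For the upper bound we start from Jensen's formula, which writes $\sum_j\log^+|\lambda_j|$ as the mean of $\log|\det(z-A)|$ over the unit circle. Mohanty and Rajaraman \cite{MR} have also used this formula to bound spectral radii. Our new step is to view a power of the determinant as a resultant. This allows each row to be replaced by a random polynomial of high degree whose size is governed by one scalar variable. The gain is that a diagonal scaling can then be chosen \emph{after} these variables have been revealed. The replacement is an algebraic form of a known principle, that the expected zero currents of independent random polynomials multiply \cite{SZ}. Maurey's form \cite{Maurey} of Talagrand's concentration inequality then removes the dimension.

The identity \eqref{eq:sign} is a Kac--Rice computation, in the tradition of \cite{EKS}, in which the Jacobian keeps its sign. Because the rows are independent, the expected Jacobian is the Jacobian of a deterministic map. Birnbaum's peakedness comparison \cite{Birnbaum} shows that this map is injective, and its image is essentially $\{u:\Lambda(u)<r\}$.

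The formula involving $\Theta(S)$ follows from an estimate on the self-intersections of a Markov chain, stopped at a time adapted to the profile. These three arguments occupy Sections \ref{sec:upper}, \ref{sec:sign} and \ref{sec:theta}.

\section{Resultants and the upper bounds}\label{sec:upper}

In this section a \emph{form} is a homogeneous polynomial with complex coefficients. Every coefficient $\zeta$ of the random forms that we use satisfies $\E\log^+|\zeta|<\infty$. Hence all expected logarithms below exist in $[-\infty,\infty)$, and Fubini's theorem applies to them. The symbols $\omega_j,\omega_{ij}$ denote independent uniform points of the unit circle. Applying the identity $\E\log|a+\omega b|=\log(|a|\vee|b|)$ to one variable at a time gives
\begin{equation}\label{eq:steinhaus}
\E\log\Big|c_0+\sum_{j\ge1}\omega_jc_j\Big|\ge\max_{j\ge0}\log|c_j| .
\end{equation}

\subsection{A replacement principle}

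We recall three properties of the resultant of $n$ forms $f_1,\dots,f_n$ of degree $k$ on $\C^n$; see \cite[Chapter 3]{CLO} and \cite[Chapter 13]{GKZ}.
\begin{enumerate}
\item[(R1)] $\Res(f_1,\dots,f_n)$ is a polynomial in the coefficients, homogeneous of degree $k^{n-1}$ in those of each $f_i$. It vanishes if and only if the $f_i$ have a common zero $v\neq0$. Also $\Res(v_1^k,\dots,v_n^k)=1$.
\item[(R2)] $\Res(f_1\circ M,\dots,f_n\circ M)=(\det M)^{k^n}\Res(f_1,\dots,f_n)$ for every $n\times n$ matrix $M$.
\item[(R3)] If all forms but $f_i$ are fixed, there are $c\in\C$ and $k^{n-1}$ points $v^{(l)}\in\C^n$, not depending on $f_i$, such that $\Res(f_1,\dots,f_n)=c\prod_lf_i(v^{(l)})$.
\end{enumerate}
Property (R3) is Poisson's formula. It needs no genericity assumption. If the other forms have infinitely many common projective zeros, the resultant vanishes identically in $f_i$. Otherwise (R1) shows that its zero set is a finite union of hyperplanes $\{f_i:f_i(v)=0\}$, so it is a product of the corresponding linear functions.

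Let $P=(P_1,\dots,P_n)$ be a system of forms of degree $k$ in $(w,v)\in\C\times\C^n$. Define
$$
\J(P)=\frac1{k^n}\int_{|z|=1}\log\big|\Res_v\big(P_1(zv_1,v),\dots,P_n(zv_n,v)\big)\big|\,\frac{|dz|}{2\pi}.
$$
For the system $P_i=(w-a_i\cdot v)^k$ the resultant is $\det(z-A)^{k^n}$. By Jensen's formula, $\J(P)$ then equals
\begin{equation}\label{eq:jensen}
J(A):=\sum_{j=1}^n\log^+|\lambda_j(A)| .
\end{equation}

\begin{lemma}\label{lem:replace}
Let each of $P$ and $P'$ be a system of $n$ independent random forms of degree $k$. Suppose that for all $i$, all $v\in\C^n$ and all $|z|=1$,
$$
\E\log|P_i(zv_i,v)|\le\E\log|P_i'(zv_i,v)|+kc_i .
$$
Then $\E\J(P)\le\E\J(P')+\sum_ic_i$.
\end{lemma}

\begin{proof}
Take $P$ and $P'$ independent, fix $z$, and replace $P_i$ by $P_i'$ for one $i$ at a time. Condition on the other $n-1$ forms. By (R3), the logarithm of the modulus of the resultant is a constant plus a sum of $k^{n-1}$ terms $\log|P_i(zv_i^{(l)},v^{(l)})|$, at points that do not depend on the $i$-th form. So the replacement lowers its expectation by at most $k^nc_i$. Sum over $i$ and integrate over $z$.
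\end{proof}

Call a form of degree $k$ \emph{monic} if the coefficient of $w^k$ is $1$. The next lemma is a version of Gershgorin's theorem that tolerates exceptional rows.

\begin{lemma}\label{lem:gersh}
Let $P$ be a deterministic system of monic forms of degree $k$, and let $x\in(0,\infty)^n$. Call $i$ \emph{good} if $P_i(w,v)\ne0$ whenever $|w|\ge x_i$ and $|v|\le x$. Put
$$
M_i=x_i^{-1}\max\big\{|P_i(w,v)|^{1/k}:|w|\le x_i,\ |v|\le x\big\}.
$$
Then
$$
\J(P)\le\sum_{i\text{ not good}}\Big(\log M_i+\frac{\log 2n}k\Big).
$$
\end{lemma}

\begin{proof}
By (R1) and (R2), replacing each $P_i$ by $x_i^{-k}P_i(x_iw,\diag(x)v)$ does not change $\J$. So assume that $x=(1,\dots,1)$.

Suppose first that every index is good. The resultant in the definition of $\J$ is a polynomial in $z$. It is monic of degree $nk^n$ by (R1), since $z^{-k}P_i(zv_i,v)\to v_i^k$ as $z\to\infty$. If it vanished at some $|z|\ge1$, there would be a common zero $v$ with $\|v\|_\infty=1$. An index with $|v_i|=1$ would then not be good. So all roots lie in the open unit disk, and $\J(P)=0$.

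In general, keep the forms with good indices and replace the others by
$$
P_i'=w^k+\frac1{2n}\sum_j\omega_{ij}v_j^k .
$$
Every index is now good, so $\J(P')=0$. For a replaced index and $|z|=1$, \eqref{eq:steinhaus} gives
$$
\log|P_i(zv_i,v)|\le k\log M_i+k\log\|v\|_\infty\le\E\log|P_i'(zv_i,v)|+k\log M_i+\log2n .
$$
Now apply Lemma \ref{lem:replace}.
\end{proof}

\begin{lemma}\label{lem:noise}
For $0<\delta\le1$ there is $m=m(n,\delta)\ge1$ with the following property. For every seminorm $N$ on $\C^n$ and every $k\ge1$, there is a random form $R$ of degree $k$ such that, for all $v\in\C^n$ and $c_0\in\C$,
$$
|R(v)|\le mN(v)^k,\qquad \E\log|c_0+R(v)|\ge\max\big\{\log|c_0|,\ k\log N(v)-k\delta\big\}.
$$
\end{lemma}

\begin{proof}
Take a $(1-e^{-\delta})$-net $\ell_1,\dots,\ell_m$ of the unit ball of the dual of $\C^n/\ker N$. By the volume bound, $m$ can be chosen to depend only on $n$ and $\delta$. Then $e^{-\delta}N\le\max_j|\ell_j|\le N$. Put $R=\sum_j\omega_j\ell_j^k$ and use \eqref{eq:steinhaus}.
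\end{proof}

We will let $k\to\infty$ with $n$ and $\delta$ fixed, so the size of $m$ plays no role.

\subsection{Logarithmic estimate I: complex Gaussian entries}

We begin with the case in which the construction is simplest.

\begin{proposition}\label{prop:complex}
In the setting of Theorem \ref{thm:complex}, let $F_i(v)=(S|v|^2)_i^{1/2}$. Then
$$
\E J(A)\le\E\inf_{x>0}\sum_i\log^+\frac{\sqrt{E_i}\,F_i(x)}{x_i}.
$$
\end{proposition}

\begin{proof}
Let $R_i$ be given by Lemma \ref{lem:noise} for the seminorm $F_i$. Take these forms independent of each other and of $E$, and put $P_i=w^k+E_i^{k/2}R_i(v)$. The variable $a_i\cdot v$ has the law of $\omega\sqrt{E_i}F_i(v)$. Therefore
$$
\E\log|w-a_i\cdot v|=\E\log\big(|w|\vee\sqrt{E_i}F_i(v)\big)\le k^{-1}\E\log|P_i(w,v)|+\delta .
$$
Lemma \ref{lem:replace} gives $\E J(A)\le\E\J(P)+n\delta$.

Now fix a realization of $P$ and any $x>0$. Put $t_i=\sqrt{E_i}F_i(x)/x_i$. If $mt_i^k<1$, then $i$ is good. Otherwise $M_i^k\le1+mt_i^k\le2mt_i^k$. By Lemma \ref{lem:gersh},
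$$
\J(P)\le\sum_i\log^+t_i+\frac{n\log(4mn)}k .
$$
Take the infimum over $x$ and then the expectation. Finally let $k\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Logarithmic estimate II: general rows}

By \eqref{eq:defN}, the function $v\mapsto N_i(|v|,t)$ is a seminorm on $\C^n$. Also $N_i(x,t)$ is nondecreasing in $x$ and in $t$, and
\begin{equation}\label{eq:Nprops}
\|a_i\cdot v\|_p\le N_i(|v|,p)\quad(p\ge1),\qquad N_i(x,s)\le\Big(1\vee\frac st\Big)N_i(x,t)\quad(s,t>0).
\end{equation}

Without rotation invariance, the expansion of $\E\log|w-a_i\cdot v|$ at $w=\infty$ contains all the moments of $a_i\cdot v$. We reproduce them by choosing a random integer $p$ and letting the new form carry the $p$-th moment only.

\begin{proposition}\label{prop:general}
In the setting of Theorem \ref{thm:rows}, let $p_1,\dots,p_n$ be independent, with $\PP(p_i=p)=2^{-p}$ for integers $p\ge1$. Then
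$$
\E J(A)\le\E\inf_{x>0}\sum_i\log^+\frac{2e^8N_i(x,p_i+1)}{x_i}.
$$
\end{proposition}

\begin{proof}
Let $m=m(n,1)$ be as in Lemma \ref{lem:noise}, and take $k$ with $e^k>2m$.

\textbf{Step 1: Construction of the forms.} Fix $i$ and omit it from the notation. For $p\ge1$ put
$$
X=a_i\cdot v,\qquad\mu_p(v)=\E X^p,\qquad\nu_p(v)=N_i(|v|,p+1),\qquad H_p(w,v)=\frac{2^p\mu_p(v)}{p\,w^p}.
$$
The function $\mu_p$ is a form of degree $p$, and $|\mu_p|\le\nu_p^p$. Hence
$$
\Phi_p(w,v)=w^k\sum_{0\le j\le k/p}\frac{(-kH_p(w,v))^j}{j!}
$$
is a monic form of degree $k$. With $\theta=2\nu_p(v)/|w|$ we have $|H_p|\le\theta^p$. Bounding term by term gives
\begin{equation}\label{eq:Phiupper}
|\Phi_p(w,v)|\le e^k\big(|w|\vee2\nu_p(v)\big)^k .
\end{equation}
If $\theta\le e^{-3}$, the omitted terms of the exponential series have total modulus at most $\theta^ke^k\le e^{-2k}$, while $|e^{-kH_p}|\ge e^{-k}$. So
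\begin{equation}\label{eq:Philower}
|\Phi_p(w,v)|\ge\tfrac12|w|^ke^{-k\Re H_p}\ge\tfrac12e^{-k}|w|^k\qquad\text{if }|w|>2e^3\nu_p(v).
\end{equation}
Let $R_p$ be given by Lemma \ref{lem:noise}, with $\delta=1$, for the seminorm $2e^5\nu_p$. Put $P_i=\Phi_{p_i}+R_{p_i}$. All the random ingredients, for all rows, are taken independent.

\textbf{Step 2: Comparison with the original row.} We claim that for all $(w,v)$,
\begin{equation}\label{eq:claim}
\E\log|w-X|\le k^{-1}\big(\E\log|P_i(w,v)|+\log2\big).
\end{equation}
The sequence $\nu_p=\nu_p(v)$ is nondecreasing. Let $q\in\{0,1,\dots,\infty\}$ be the number of $p\ge1$ with $|w|>2e^3\nu_p$. By Lemma \ref{lem:noise} and \eqref{eq:Philower}, the right side of \eqref{eq:claim} is at least
\begin{equation}\label{eq:rhs}
\sum_{p\le q}2^{-p}\big(\log|w|-\Re H_p\big)+\sum_{p>q}2^{-p}\log(2e^4\nu_p).
\end{equation}
If $q=0$, then $\E\log|w-X|\le\log(|w|+\nu_1)\le\log(2e^4\nu_1)$, and the claim follows.

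Suppose that $1\le q<\infty$. For $p>q$ we have $\log(2e^4\nu_p)\ge\log|w|+1$. So \eqref{eq:rhs} is at least
$$
\log|w|-\Re\sum_{p\le q}\frac{\mu_p}{p\,w^p}+2^{-q}.
$$
On the other hand, for every $\zeta\in\C$,
$$
\log|1-\zeta|+\Re\sum_{p\le q}\frac{\zeta^p}p\le2(2|\zeta|)^{q+1}.
$$
For $|\zeta|\le1/2$ this follows from the Taylor series. For $|\zeta|>1/2$ it follows by bounding the left side by $|\zeta|+\sum_{p\le q}|\zeta|^p$. Take $\zeta=X/w$ and use $\|X\|_{q+1}\le\nu_q<|w|/(2e^3)$. This gives
\begin{equation}\label{eq:weier}
\E\log|w-X|\le\log|w|-\Re\sum_{p\le q}\frac{\mu_p}{p\,w^p}+2e^{-3(q+1)}.
\end{equation}
The claim follows because $2e^{-3(q+1)}\le2^{-q}$.

If $q=\infty$, then \eqref{eq:weier} holds with every positive integer in place of $q$, and its right side converges to \eqref{eq:rhs}. This proves \eqref{eq:claim} in all cases. By Lemma \ref{lem:replace},
$$
\E J(A)\le\E\J(P)+\frac{n\log 2}k .
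$$

\textbf{Step 3: The bound for a fixed realization.} Fix $P$ and $x>0$, and put $t_i=2e^7N_i(x,p_i+1)/x_i$. For $|v|\le x$ we have $|R_{p_i}(v)|\le m(e^{-2}t_ix_i)^k$. If $t_i\le1$, this is less than $\frac12e^{-k}x_i^k$, so $i$ is good by \eqref{eq:Philower}. If $t_i>1$, then \eqref{eq:Phiupper} gives $M_i^k\le2(et_i)^k$. By Lemma \ref{lem:gersh},
$$
\J(P)\le\sum_i\log^+(et_i)+\frac{n\log4n}k .
$$
Take the infimum over $x$, then the expectation, and let $k\to\infty$.
\end{proof}

\subsection{Dimension-free tail bounds}

The sums in Propositions \ref{prop:complex} and \ref{prop:general} have $n$ terms. The next lemma bounds them with no dependence on $n$.

\begin{lemma}\label{lem:maurey}
For every measurable $\mathcal C\subset(0,\infty)^n$ and $0<\epsilon\le1$,
$$
\E\inf_{y\in\mathcal C}\sum_i\Big(\Big|\log\frac{E_i}{y_i}\Big|-\epsilon\Big)_+\le\frac C\epsilon\log\frac1{\PP(E\in\mathcal C)}.
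$$
\end{lemma}

\begin{proof}
Let $Z_1,\dots,Z_n$ be independent with density $\frac12e^{-|t|}$, and let $W(t)=|t|\wedge t^2$. Maurey's inequality \cite[Theorem 1]{Maurey} implies that for every measurable $B\subset\R^n$,
$$
\E\exp\Big(c\inf_{z\in B}\sum_iW(Z_i-z_i)\Big)\le\frac1{\PP(Z\in B)} .
$$
Let $T:\R\to\R$ be the increasing bijection for which $T(Z_i)$ has the law of $\log E_i$. Write $s=e^{T(z)}$. For $z<0$ we have $1-e^{-s}=e^z/2$, so $s<\log2$ and $T'(z)=(e^s-1)/s$. For $z>0$ we have $s=z+\log2$ and $T'(z)=1/s$. In both cases $T'\le1/\log2<3/2$. Take $B=\{z:(e^{T(z_i)})_i\in\mathcal C\}$. The lemma now follows from Jensen's inequality and the bound $(\frac32|t|-\epsilon)_+\le2W(t)/\epsilon$.
\end{proof}

We will also use the elementary inequality
\begin{equation}\label{eq:elem}
1\wedge\Big(K\log\frac1{1-\delta}\Big)\le2K\delta\qquad(K\ge1,\ 0\le\delta\le1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:complex}]
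Let $\mathcal C=\{y:\rho(yS)\le r^2\}$. For $y\in\mathcal C$ and $r'>r$ there is $x>0$ with $\sqrt{y_i}F_i(x)\le r'x_i$ for all $i$. Apply Proposition \ref{prop:complex} to $A/(e^{\epsilon/2}r)$, insert this $x$ in the infimum, and let $r'\downarrow r$. We obtain
$$
\frac\epsilon2\,\E\,\#\{j:|\lambda_j|>e^\epsilon r\}\le\E J\Big(\frac A{e^{\epsilon/2}r}\Big)\le\frac12\,\E\inf_{y\in\mathcal C}\sum_i\Big(\log\frac{E_i}{y_i}-\epsilon\Big)_+ .
$$
Lemma \ref{lem:maurey} gives the first assertion. The second follows from \eqref{eq:elem}.
\end{proof}

For general rows we need one more fact: small random multipliers lower a Perron value only by a constant factor. It rests on the log-convexity found by Kingman \cite{Kingman} in the linear case.

\begin{lemma}\label{lem:mult}
Let $F=(F_i)$ be such that each $v\mapsto F_i(|v|)$ is a seminorm. Let $\eta\in(0,1]^n$ be random, with $\E\log(1/\eta_i)\le3$ for all $i$. Then $\pf(\eta F)\ge e^{-6}\pf(F)$ with probability at least $1/2$.
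\end{lemma}

\begin{proof}
Assume that $\pf(F)>0$. On the positive cone each $F_i$ is a supremum of linear functions with nonnegative coefficients. So $y\mapsto\log F_i(e^y)$ is convex, unless $F_i=0$. Therefore
$$
\gamma(u)=\log\pf(e^uF)=\inf_{y\in\R^n}\max_i\big(u_i+\log F_i(e^y)-y_i\big)
$$
is finite and convex. It is also nondecreasing, and $\gamma(u+t\mathbf 1)=\gamma(u)+t$. Hence a subgradient $\pi$ at $0$ is a probability vector, and
$$
\gamma(\log\eta)\ge\gamma(0)-\sum_i\pi_i\log(1/\eta_i).
$$
Apply Markov's inequality to the last sum.
\end{proof}

The hypothesis holds for $\eta=E\wedge1$ conditionally on $E\vee1$, and for $\eta=g^2\wedge1$ conditionally on $g^2\vee1$. Indeed, when conditioned to lie in $(0,1)$, the variables $E_i$ and $|g_i|$ have densities at most $2$ and $3/2$ respectively.

\begin{proof}[Proof of Theorem \ref{thm:rows}]
Let $\bar\Gamma(y)$ be the Perron value of $x\mapsto(N_i(x,y_i\vee1))_i$, and let $\mathcal C=\{y:\bar\Gamma(y)\le r\}$. In Proposition \ref{prop:general} we may take $p_i=\lceil E_i/\log2\rceil$, so that $p_i+1\le4(E_i\vee1)$. For $y\in\mathcal C$ choose $x>0$ with $N_i(x,y_i\vee1)\le2rx_i$ for all $i$. By \eqref{eq:Nprops},
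$$
N_i(x,p_i+1)\le8rx_i\,e^{|\log(E_i/y_i)|}.
$$
Apply Proposition \ref{prop:general} to $A/(16e^9r)$, and then Lemma \ref{lem:maurey} with $\epsilon=1$:
$$
\PP\big(\rho(A)>16e^{10}r\big)\le\E J\Big(\frac A{16e^9r}\Big)\le\E\inf_{y\in\mathcal C}\sum_i\Big(\Big|\log\frac{E_i}{y_i}\Big|-1\Big)_+\le C\log\frac1{\PP(E\in\mathcal C)}.
$$
By \eqref{eq:elem}, the left side is at most $C\,\PP(\bar\Gamma(E)>r)$. Next, $N_i(x,E_i)\ge(E_i\wedge1)N_i(x,E_i\vee1)$. So Lemma \ref{lem:mult}, applied conditionally on $E\vee1$, gives $\PP(\bar\Gamma(E)>r)\le2\,\PP(\Gamma>e^{-6}r)$. This proves the first assertion.

For independent centered subgaussian entries, $\|a_i\cdot v\|_p\le CK\sqrt p\,(S|v|^2)_i^{1/2}$. Hence $N_i(x,t)\le CK\sqrt t\,(Sx^2)_i^{1/2}$ and $\Gamma\le CK\sqrt{\rho(ES)}$. This gives the tail bound in \eqref{eq:subgauss}. The bound on the mean follows by integration and Proposition \ref{prop:theta} below, whose proof does not use the present theorem.
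\end{proof}

\section{The sign of the characteristic polynomial}\label{sec:sign}

In this section we prove Theorem \ref{thm:unimodal}. We use two classical facts; see \cite[Chapter 1]{DJ}. By Khinchine's theorem, a symmetric unimodal variable has the law of $b\xi$, where $b\ge0$ is random and $\xi$ is independent of $b$ and uniform on $[-1,1]$. By Wintner's theorem, sums of independent symmetric unimodal variables are symmetric unimodal.

Let $Z$ be symmetric unimodal and $c_0>0$. The function $h(s)=\PP(|Z+s|\le c_0)$ is even and nonincreasing in $|s|$, and its integral is $2c_0$. By conditioning on one summand we recover Birnbaum's comparison \cite{Birnbaum}:
\begin{enumerate}
\item[(B)] If the $Z_j$ are independent and symmetric unimodal, then $\PP(|\sum_jv_jZ_j|\le c_0)$ depends only on the numbers $|v_j|$, $v_j\in\R$, and is nonincreasing in each of them.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:unimodal}, the identity \eqref{eq:sign}]
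Write $a_{ij}=b_{ij}\xi_{ij}$ as in Khinchine's theorem. Given $(b_{ij})$, the determinant $\det(r-A)$ is a polynomial in the $\xi_{ij}$ with constant term $r^n$. So it is almost surely nonzero for each $r>0$. By dominated convergence,
$$
s(r)=\E\sgn\det(r-A)
$$
is continuous on $(0,\infty)$. We will prove that
\begin{equation}\label{eq:sandwich}
\PP(\Lambda<1)\le s(1)\le\PP(\Lambda\le1).
\end{equation}
Applying this to $A/r$ and using continuity gives $s(r)=\PP(\Lambda\le r)$, which is \eqref{eq:sign}.

\textbf{Step 1: The expected sign is the integral of a Jacobian.} Take $g$ independent of $A$. The function $\varphi(t)=\E\sgn(t-g_1)$ is a smooth increasing bijection from $\R$ to $(-1,1)$. The map $v\mapsto(\varphi(v_i-a_i\cdot v))_i$ on $\R^n$ has Jacobian matrix
$$
K(v)=\big((\delta_{ij}-a_{ij})\,\varphi'(v_i-a_i\cdot v)\big)_{ij}.
$$
A linear change of variables shows that almost surely
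\begin{equation}\label{eq:degree}
\int_{\R^n}\det K(v)\,dv=2^n\sgn\det(1-A),\qquad\int_{\R^n}|\det K(v)|\,dv=2^n .
\end{equation}

Let $\Psi_i(v)=\E\varphi(v_i-a_i\cdot v)$. This function is continuous. The density $f$ of the absolutely continuous part of $a_{ij}$ satisfies $|t|f(t)\le1/2$, by unimodality. Integrating first over $a_{ij}$ therefore gives
$$
\E\big[|a_{ij}|\varphi'(v_i-a_i\cdot v)\big]\le1/|v_j| .
$$
By Fubini's theorem, on each open orthant $\Psi$ has the locally bounded weak derivative $\E K$. Thus $\Psi$ is locally Lipschitz there, and $D\Psi=\E K$ almost everywhere. The rows of $K(v)$ are independent, so $\E\det K(v)=\det\E K(v)$.

By symmetry of the entries, $\Psi_i(v)=\sgn(v_i)\psi_i(|v|)$, where
$$
\psi_i(x)=\PP\big(|a_i\cdot x+g_i|\le x_i\big),\qquad\psi:(0,\infty)^n\to(0,1)^n .
$$
So all $2^n$ orthants contribute equally to $\int\det D\Psi$. Taking expectations in \eqref{eq:degree} gives
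\begin{equation}\label{eq:jac}
s(1)=\int_{(0,\infty)^n}\det D\psi(x)\,dx .
\end{equation}

\textbf{Step 2: The map $\psi$ is injective and preserves orientation.} By (B), $\psi_i$ is nonincreasing in $x_j$ for $j\ne i$. Let $h$ be the function associated above with $Z=a_i\cdot x$ and $c_0=x_i$. Then $\psi_i(tx)=\E h(g_i/t)$. This is strictly increasing in $t>0$, because $h$ is a mixture of indicators of bounded symmetric intervals and has positive integral.

Let $x\ne y$. After exchanging them if necessary, $t=\max_jy_j/x_j>1$. If the maximum is attained at $i$, then $\psi_i(y)\ge\psi_i(tx)>\psi_i(x)$. So $\psi$ is injective.

At a point of differentiability, the same two monotonicity properties show that $D\psi(x)\diag(x)$ has nonpositive off-diagonal entries and nonnegative row sums. Its real eigenvalues are nonnegative by Gershgorin's theorem, so $\det D\psi(x)\ge0$. By \eqref{eq:jac} and the area formula, $s(1)$ is the Lebesgue measure of the image of $\psi$.

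\textbf{Step 3: The image of $\psi$.} If $u=\psi(x)$, then $\PP(|a_i\cdot x|\le x_i)\ge u_i$ by (B). This says that $Q_i(x,u_i)\le x_i$ for all $i$. Hence $\Lambda(u)\le1$.

Conversely, suppose that $\Lambda(u)<1$, and choose $x>0$ with $Q_i(x,u_i)<x_i$ for all $i$. The distribution function of $|a_i\cdot x|$ is concave on $[0,\infty)$. It is therefore continuous at $x_i$, and it increases strictly until it reaches $1$. It follows that
$$
\lim_{t\to\infty}\psi_i(tx)=\PP(|a_i\cdot x|\le x_i)>u_i .
$$
After rescaling $x$, we may assume that $\psi(x)\ge u$. For $y\ge0$ let $T_i(y)>0$ be the unique number with $\PP(|a_i\cdot y+g_i|\le T_i(y))=u_i$. The map $T$ is monotone by (B), and $T(x)\le x$. By Tarski's theorem it has a fixed point $y$ in the box $\{0\le y\le x\}$. Then $y>0$ and $\psi(y)=u$.

So the image of $\psi$ lies between $\{u:\Lambda(u)<1\}$ and $\{u:\Lambda(u)\le1\}$. This proves \eqref{eq:sandwich}.
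\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unimodal}, the comparison \eqref{eq:twosided}]
The lower bound follows from \eqref{eq:sign}, since $\det(r-A)<0$ forces a real eigenvalue larger than $r$. We turn to the upper bound.

\textbf{Uniform entries.} Suppose first that the $b_{ij}$ are deterministic. Fix $i$ and $x>0$. The variable $Z=a_i\cdot x$ is either zero or has an even log-concave density. In the second case $s\mapsto-\log\PP(|Z|>s)$ is convex and vanishes at $0$. In both cases
$$
q(t)=Q_i(x,1-e^{-t})
$$
is nonnegative, nondecreasing and concave, so $q(s)\le(1\vee\frac st)q(t)$. Since $|Z|$ has the law of $q(E_1)$ and $\|E_1\|_p\le p$, we get $\|Z\|_p\le2q(p)$ for $p\ge1$. For complex $v$ with $|v|\le x$, splitting $v$ into real and imaginary parts and using (B) gives $\|a_i\cdot v\|_p\le2\|Z\|_p$. Therefore
$$
N_i(x,t)\le4\sup_{p\ge1}\Big(1\wedge\frac tp\Big)q(p)\le4q(t).
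$$
With $U_i=1-e^{-E_i}$, this shows that $\Gamma\le4\Lambda$. Theorem \ref{thm:rows} and \eqref{eq:sign} now give
\begin{equation}\label{eq:mix}
\PP\big(\rho(A)>Cr\big)\le C\,\PP\big(\det(r-A)<0\big).
\end{equation}

\textbf{General entries.} Both sides of \eqref{eq:mix} are linear in the law of $A$. So we may apply it conditionally on $(b_{ij})$ and average. Thus \eqref{eq:mix} holds for all independent symmetric unimodal entries. Applying \eqref{eq:sign} to the unconditioned matrix completes the proof.
\end{proof}

\section{The deterministic formula}\label{sec:theta}

By Example \ref{ex:stable}, Theorem \ref{thm:unimodal} gives \eqref{eq:gausstail}. Integrating over $r$ gives the first equivalence in \eqref{eq:gaussmean}. The variable $g_i^2$ is stochastically dominated by $2E_i$, and the Perron root is monotone in the entries. So the following proposition completes the proof of Theorem \ref{thm:gauss}.

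\begin{proposition}\label{prop:theta}
For every nonnegative matrix $S$,
$$
\E\rho(ES)\le C\,\Theta(S),\qquad\PP\big(\rho(g^2S)\ge c\,\Theta(S)\big)\ge c .
$$
\end{proposition}

\subsection{Self-intersections of a Markov chain}

When $S$ is a stochastic matrix, let $(X_t)$ be the Markov chain with transition matrix $S$, and write $\mathbf E_a$ for its expectation when $X_0=a$. Let $d_i^t=\#\{s<t:X_s=i\}$. Let $e_h$ denote the $h$-th coordinate vector.

\begin{lemma}\label{lem:chain}
Let $S$ be stochastic, $V\subset[n]$, $\theta\ge1$, and let $\ell\ge1$ be an integer. Suppose that $\rho((1+d)S)\le\theta$ for every $d\ge0$ supported in $V$ with $\sum_id_i\le\ell$. Then for every $a$,
$$
\mathbf E_a\Big[\prod_id_i^\ell!\ ;\ X_0,\dots,X_{\ell-1}\in V\Big]\le(12\theta)^\ell .
$$
\end{lemma}

\begin{proof}
For $d$ as in the hypothesis, put $T_d=(2\theta)^{-1}(1+d)S$ and $x^d=\sum_{s\ge0}T_d^s\mathbf 1$. Then $\rho(T_d)\le1/2$, $x^d\ge\mathbf 1$ and $T_dx^d\le x^d$.

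Suppose that $d'=d+e_h$ also satisfies the hypothesis. The resolvent identity gives
$$
x^{d'}-x^d=(1-T_{d'})^{-1}(T_{d'}-T_d)x^d\le x^d_h\,(1-T_{d'})^{-1}e_h .
$$
A diagonal entry of a nonnegative matrix is at most its spectral radius. Hence $(T_{d'}^s)_{hh}\le2^{-s}$, and so $x_h^{d'}\le3x_h^d$.

For $0\le t\le\ell$ let $M_t=x^{d^t}_{X_t}\prod_id_i^t!$ if $X_0,\dots,X_{t-1}\in V$, and let $M_t=0$ otherwise. Suppose that $t<\ell$ and $X_0,\dots,X_t\in V$, with $X_t=h$. Then $d^{t+1}=d^t+e_h$, and
$$
\mathbf E_a[M_{t+1}\mid X_0,\dots,X_t]=(1+d^t_h)\,(Sx^{d^{t+1}})_h\prod_id_i^t!\le2\theta\,x_h^{d^{t+1}}\prod_id_i^t!\le6\theta M_t .
$$
In the remaining cases $M_{t+1}=0$. Since $M_0\le2$, we get $\mathbf E_aM_\ell\le2(6\theta)^\ell$. The lemma follows because $x^d\ge\mathbf 1$.
\end{proof}

\subsection{Proof of the formula}

\begin{proof}[Proof of Proposition \ref{prop:theta}, the upper bound]
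Write $\Theta=\Theta(S)$. Both sides of the bound are continuous in $S$, so we may assume that $S$ has positive entries. Both are homogeneous and invariant under diagonal similarity, so we may also assume that $S$ is stochastic. Then $\Theta\ge1$.

\textbf{Step 1: Assigning a scale to each vertex.} For an integer $m\ge0$, apply Definition \ref{def:theta} with $k=\lfloor e^{2^m}\rfloor$. This gives a set $I_m$ with $|I_m|\le e^{2^m}$ such that $\rho((1+d)S)\le\Theta$ whenever $d\ge0$ vanishes on $I_m$ and $\sum_id_i\le2^m$. When $e^{2^m}\ge n$ we take $I_m=[n]$. Let $L_i=2^m$, where $m$ is the least integer with $i\in I_m$. Then
\begin{equation}\label{eq:Lsum}
\sum_ie^{-2L_i}\le\sum_{m\ge0}e^{-2^m}<1 .
\end{equation}
Define the bounded stopping time $\tau=\min\{t\ge1:L_{X_t}\le t\}$.

\textbf{Step 2: Moments up to the stopping time.} Fix $\ell\ge1$. Split $\{0,\dots,\ell-1\}$ into the singleton $\{0\}$ and its nonempty intersections with the intervals $[2^m,2^{m+1})$. Suppose that $\tau=\ell$ and that $t$ lies in the piece with index $m$. Then $L_{X_t}>t\ge2^m$, so $X_t\notin I_m$. This piece has length at most $2^m$, so Lemma \ref{lem:chain} applies to it with $V=[n]\setminus I_m$.

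Merge the pieces from left to right, using $(a+b)!\le2^{a+b}a!\,b!$ at each vertex. The lengths of the successive unions sum to at most $3\ell$. So $\prod_id_i^\ell!$ is at most $8^\ell$ times the product of the corresponding quantities for the separate pieces. The Markov property and Lemma \ref{lem:chain} give
$$
\mathbf E_a\Big[\prod_id_i^\ell!\ ;\ \tau=\ell\Big]\le(96\Theta)^\ell .
$$
Consider the following functions of $E$:
$$
Z_a=\mathbf E_a\Big[(192\Theta)^{-\tau}\prod_{t<\tau}E_{X_t}\Big],\qquad Y=1\vee\max_ae^{-2L_a}Z_a .
$$
Since $\E E_i^j=j!$, we have $\E Z_a\le\sum_{\ell\ge1}2^{-\ell}=1$. By \eqref{eq:Lsum}, $\E Y\le2$.

\textbf{Step 3: Bounding the Perron root.} Fix $E$. Let $\varrho=\rho(ES)$, with right Perron vector $y>0$. Normalize $y$ so that $y_i\le e^{2L_i}$ for all $i$, with equality at some index $a$. The process $\varrho^{-t}y_{X_t}\prod_{s<t}E_{X_s}$ is a martingale, and $y_{X_\tau}\le e^{2\tau}$ by the definition of $\tau$. Optional stopping gives
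$$
e^{2L_a}\le\mathbf E_a\Big[(e^2/\varrho)^\tau\prod_{t<\tau}E_{X_t}\Big].
$$
If $\varrho>192e^2\Theta Y$, the right side would be strictly less than $Z_a/Y\le e^{2L_a}$, which is impossible. So $\varrho\le192e^2\Theta Y$, and $\E\varrho\le384e^2\Theta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:theta}, the lower bound]
Let $k$ attain the maximum in Definition \ref{def:theta}, and put $p=\log(k+2)$. For every $I$ with $|I|\le k$ there is $d\ge0$, vanishing on $I$, with $\sum_id_i\le p$ and $\rho((1+d)S)\ge\Theta$. Replace the coordinates of $d$ that are smaller than $1$ by $0$. The new vector has at most $p$ nonzero coordinates and satisfies $\rho((1+d)S)\ge\Theta/2$. Taking for $I$ the union of the supports already chosen, we construct $\lfloor k/p\rfloor+1$ such vectors with disjoint supports.

Choose a universal $c_0\in(0,1)$ such that $\PP(g_1^2\ge c_0s)\ge e^{-s/2}$ for all $s\ge1$. For the vectors just constructed, the events $\{g^2\ge c_0d\}$ are independent. Each has probability at least $e^{-p/2}=(k+2)^{-1/2}$. Since $(\lfloor k/p\rfloor+1)(k+2)^{-1/2}\ge c$, at least one of them occurs with probability bounded below by a universal constant. On such an event, $1+d\le2c_0^{-1}(g^2\vee1)$, and so
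$$
\rho\big((g^2\vee1)S\big)\ge c_0\Theta/4 .
$$
Apply Lemma \ref{lem:mult} conditionally on $g^2\vee1$ to finish the proof.
\end{proof}

\subsection{Symmetric profiles}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
By Theorem \ref{thm:gauss}, it suffices to show that
$$
\Theta(S)\asymp\rho(S)+\max_k(\kappa_k^*)^2\sqrt{\log(k+1)}+\max_k(\beta_k^*)^2\log(k+1).
$$
Let $D=\diag(d)$. Since $S=(s_{ij})$ is symmetric, $\rho((1+d)S)$ is the operator norm of the nonnegative matrix $B_d=(1+D)^{1/2}S(1+D)^{1/2}$.

\textbf{The upper bound.} Suppose that $d$ vanishes on $I$ and $\sum_id_i\le p$. Using $\sqrt{1+d}\le1+\sqrt d$, we get
$$
\|B_d\|\le\|S\|+2\|D^{1/2}S\|_{\rm HS}+\|D^{1/2}SD^{1/2}\|_{\rm HS}\le\rho(S)+2\sqrt p\max_{i\notin I}\kappa_i^2+p\max_{i\notin I}\beta_i^2 .
$$
Given $k\le n$, let $j=\lfloor k/2\rfloor$. Let $I$ consist of the indices of the $j$ largest $\kappa_i$ and the $j$ largest $\beta_i$. The two maxima are then at most $(\kappa_{j+1}^*)^2$ and $(\beta_{j+1}^*)^2$, and $\log(k+2)\le2\log(j+2)$. This gives the upper bound.

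\textbf{The lower bound.} Taking $d=0$ gives $\Theta\ge\rho(S)$. If $|I|\le k-1$, some $i\notin I$ has $\kappa_i\ge\kappa_k^*$. Take $d=\log(k+1)e_i$. The length of the $i$-th row of $B_d$ shows that $\Theta\ge(\kappa_k^*)^2\sqrt{\log(k+1)}$.

For the last term, select $k$ entries $s_{ij}\ge(\beta_k^*)^2$ in distinct rows. If one column contains at least $\sqrt k$ of them, then
$$
\rho(S)\ge k^{1/4}(\beta_k^*)^2\ge c\,(\beta_k^*)^2\log(k+1).
$$
Otherwise let $k'=\lfloor\sqrt k/2\rfloor$. For any $I$ with $|I|\le k'$, fewer than $k$ selected entries have their row or column in $I$. So some selected entry has $i,j\notin I$. Take $d=\frac12\log(k'+2)(e_i+e_j)$. The $(i,j)$ entry of $B_d$ shows that $\Theta\ge\frac12(\beta_k^*)^2\log(k'+2)\ge c\,(\beta_k^*)^2\log(k+1)$.
\end{proof}

\appendix

\section{Further examples}

\begin{example}\label{ex:stars}(Disjoint stars)
Let $S$ be the adjacency matrix of $W\ge2$ disjoint undirected stars with $W$ leaves each, and let $A$ be real Gaussian with profile $S$. Then $\rho(S)=\sqrt W$, and each of the $W$ centers has $\kappa_i=W^{1/4}$. Corollary \ref{cor:sym} gives
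$$
\E\rho(A)\asymp(W\log W)^{1/4}.
$$
This can be seen directly, since the nonzero eigenvalues of a star with center $0$ satisfy $\lambda^2=\sum_ja_{0j}a_{j0}$. In comparison, $\sigma=\sqrt W$ is too large. Both $\sqrt{\rho(S)}+\sigma_*\sqrt{\log n}$ and $\rho((a_{ij}^2))^{1/2}$ are of order $W^{1/4}$, which is too small. The last quantity is the infimum of the length of the longest row over all diagonal conjugates of $A$. So the most direct analogue of the theorem of \cite{LvHY} is false.
\end{example}

\begin{example}\label{ex:signs}(Random signs)
Take vertices $u_j,v_j,v_j'$ for $j\in\mathbb Z/m\mathbb Z$, with directed edges $u_j\to v_j\to u_{j+1}$ and $u_j\to v_j'\to u_{j+1}$. Put independent uniform signs on the edges. Then $\Theta(S)\ge\rho(S)=\sqrt2$. The characteristic polynomial of $A$ is $z^{3m}-z^m\prod_jc_j$, where
$$
c_j=a_{u_jv_j}a_{v_ju_{j+1}}+a_{u_jv_j'}a_{v_j'u_{j+1}} .
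$$
The $c_j$ are independent, and each vanishes with probability $1/2$. So $\rho(A)=0$ with probability $1-2^{-m}$, and $\rho(A)=\sqrt2$ otherwise. The upper bound \eqref{eq:subgauss} therefore cannot be reversed for all subgaussian entries.
\end{example}

\end{document}
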